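\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\BB}{\mathsf{B}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\acl}{acl}

\title{Amenability and Ramsey expansions of countable structures}
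\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\M$ be an $\omega$-categorical structure which weakly eliminates imaginaries and has no algebraicity or, more generally, is not highly algebraic. We prove that if $\Aut(\M)$ is amenable, then $\M$ has an $\omega$-categorical Ramsey expansion. Equivalently, the universal minimal flow of $\Aut(\M)$ is metrizable. In particular, for these structures the extension property for partial automorphisms implies finite Ramsey degrees. We also show that this flow has exactly one invariant measure, and that the measure concentrates on the isomorphism class of a Ramsey expansion. It follows that $\M$ has an $\omega$-categorical Ramsey expansion carrying a quasi-invariant measure if and only if $\Aut(\M)$ has an amenable open subgroup.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Ackerman, Freer and Patel \cite{AFP}, the isomorphism class of a countable structure carries a $\Sym(\mathbb N)$-invariant probability measure exactly when the structure has no algebraicity. Conley, Jahel and Panagiotopoulos \cite{CJP} proved that it carries a quasi-invariant one exactly when the structure is {\bf not highly algebraic}: there is a finite $B$ with $\acl(A)\subseteq A\cup B$ for all finite $A$.

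The same questions make sense over a base structure $\M$. Call an expansion $\M^*$ of $\M$ {\bf random} if its $\Aut(\M)$-orbit carries an $\Aut(\M)$-invariant probability measure, and {\bf quasi-random} if the orbit carries a quasi-invariant one. The expansions that govern the dynamics of $\Aut(\M)$ are the {\bf Ramsey} expansions, for which $\Aut(\M^*)$ is extremely amenable. By \cite{KPT}, this says that the finite substructures of $\M^*$, with all orbits named, form a Ramsey class.

If $\M$ has a random Ramsey expansion, then $\Aut(\M)$ is amenable. The converse involves two well-known problems. Ivanov \cite{Iva} asked whether an $\omega$-categorical structure with amenable automorphism group has an $\omega$-categorical Ramsey expansion at all. Angel, Kechris and Lyons \cite{AKL} asked whether, given a precompact Ramsey expansion, the invariant measure on the universal minimal flow is unique and concentrates on one orbit.

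Some hypothesis is needed for each problem. Evans, Hubi\v cka and Ne\v set\v ril \cite{EHN} found an $\omega$-categorical structure with no $\omega$-categorical Ramsey expansion, and Brenner, Hubi\v cka, Jahel and Ne\v set\v ril \cite{BHJN} recently found one with amenable automorphism group. Zucker \cite{Zu1} showed that concentration on the generic orbit fails for vector spaces.

We solve both problems under the following hypothesis. Recall that an $\omega$-categorical $\M$ {\bf weakly eliminates imaginaries} if every open subgroup of $\Aut(\M)$ contains the pointwise stabilizer of a finite set with finite index.

\begin{theorem}\label{T:main}
Let $\M$ be a countably infinite $\omega$-categorical structure which weakly eliminates imaginaries and is not highly algebraic. If $\Aut(\M)$ is amenable, then $\M$ has an $\omega$-categorical Ramsey expansion. In particular, the universal minimal flow of $\Aut(\M)$ is metrizable.
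\end{theorem}

The language may be infinite, and nothing is assumed about the finite structures that $\M$ omits. This distinguishes Theorem \ref{T:main} from combinatorial criteria such as \cite{NR,HN}. The closest earlier result that we know is due to Jahel and Tsankov \cite[Corollary 1.4]{JT}. For transitive $\M$ as above without algebraicity, they showed that the extension property for partial automorphisms implies the ordering property.

Our method also identifies the invariant measure.

\begin{theorem}\label{T:UE}
Under the hypotheses of Theorem \ref{T:main}, every minimal flow of $\Aut(\M)$ has exactly one invariant probability measure. On the universal minimal flow this measure concentrates on the comeager orbit.
\end{theorem}

Unique ergodicity was previously established for particular families \cite{AKL,PS,Jah} and for the flow of linear orders \cite{JT}. The two theorems give the following counterpart of \cite{AFP,CJP}.

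\begin{corollary}\label{C:main}
Let $\M$ be a countably infinite $\omega$-categorical structure which weakly eliminates imaginaries and is not highly algebraic. Then $\M$ has a random $\omega$-categorical Ramsey expansion if and only if $\Aut(\M)$ is amenable. It has a quasi-random one if and only if $\Aut(\M)$ has an amenable open subgroup.
\end{corollary}

\subsection*{Outline and sketch of proofs}
Section \ref{S:back} contains preliminaries. Section \ref{S:ramsey} proves Theorem \ref{T:main}. Amenability turns a colouring of $k$-tuples into an invariant random colouring. We remove the randomness attached to points, then to pairs, and so on, until a deterministic colouring with finitely many values remains. At each stage the hidden variables are determined only up to a compact group, so they are permuted by a compact extension of the automorphism group. Section \ref{S:covers} shows that such an extension splits over an oligomorphic subgroup. This uses amenability a second time, to make certain cohomology groups finite. Section \ref{S:random} proves Theorem \ref{T:UE} and Corollary \ref{C:main}, and Section \ref{S:ex} gives examples.

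Several ingredients adapt known ideas. Lemma \ref{L:generic}(2) follows Bodirsky's product argument \cite{Bod}. Claim \ref{Cl:hoover} is the basic step in the Aldous--Hoover theorem \cite[Chapter 7]{Kal}, and Claim \ref{Cl:gauge} is a variant of Vershik's reconstruction theorem \cite{Ver}. For finite covers and their relation to cohomology and amalgamation, see \cite{EIM,Hru}. The alternating sums and the induction on degree in Section \ref{SS:modules} are modelled on work on FI-modules and permutation modules; see \cite{Nag,YBK}.

\section{Background}\label{S:back}

\subsection{Good groups}
Fix a countably infinite set $M$. The letters $A,B,C,F,S,T$ denote finite subsets of $M$. We write $[F]^d$ for the set of $d$-element subsets of $F$, and $I_k$ for the set of nonempty subsets of $M$ of size at most $k$. For a closed group $G\le\Sym(M)$, the pointwise stabilizer of $A$ is $G_A$, and the {\bf type} of a tuple is its orbit. The {\bf canonical structure} of $G$ has a relation for each type.

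\begin{definition}
A closed group $G\le\Sym(M)$ is {\bf good} if it is oligomorphic, has no algebraicity, and satisfies
\begin{equation}\tag{W}
\langle G_A,G_B\rangle=G_{A\cap B}\quad\text{for all }A,B.
\end{equation}
It is {\bf admissible} if it is also amenable and preserves a linear order on $M$.
\end{definition}

Let $\M$ be as in Corollary \ref{C:main} and $G=\Aut(\M)$. The union of the sets $\acl(A)\setminus A$ is finite and invariant, so it equals $\acl(\emptyset)$. If $A,B$ are algebraically closed and $G_C$ has finite index in $\langle G_A,G_B\rangle$, then $C\subseteq A\cap B$. Hence \emph{the finite index subgroup $G_{\acl(\emptyset)}$ is good on $M\setminus\acl(\emptyset)$}.

Now let $G$ be good. We use Neumann's lemma without mention: $G_F$ can move any finite subset of $M\setminus F$ off any finite set. We record four further facts.

\emph{Supports.} By (W), for each open $V\le G$ there is a least $F$ with $G_F\le V$. Since $V$ preserves $F$, the canonical structure weakly eliminates imaginaries.

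\emph{Compact quotients.} By (W), $G_F$ has no proper open normal subgroup. As Lie groups have no small subgroups, every continuous homomorphism from $G_F$ to a compact group is trivial.

\emph{Clones.} For all $F$ and $n$ there is an injection $b\colon F\times[n]\to M$, with $b(a,1)=a$, such that for every $r\colon F\to[n]$ the map $a\mapsto b(a,r(a))$ extends to an element of $G$. To see this, treat the points of $F$ one at a time, taking conjugates over all other points chosen so far.

\emph{Paths.} Let $\bar a,\bar b$ be tuples whose ranges meet in $C$. A {\bf path} is a sequence $\bar a_0,\bar b_1,\bar a_1,\dots,\bar b_n,\bar a_n$ in which all $\bar a_{i-1}\bar b_i$ and $\bar a_i\bar b_i$ have the type of $\bar a\bar b$. Condition (W) says exactly that $\bar a$ is joined by a path to every member of $G_C\bar a$. A path can be lengthened by backtracking. It can then be made {\bf disjoint}, meaning that each inner term meets every other term only in $C$: replace each inner term in turn by a conjugate over its two neighbours.

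\subsection{Flows}
Let $\BB(G)=\bigcup_F\ell^\infty(G/G_F)$, an algebra of real functions on $G$ on which $G$ acts by right translation. Then $G$ is amenable if and only if $\BB(G)$ has an invariant mean, and extremely amenable if and only if it has a multiplicative one. Both properties pass to products. Amenability passes to open subgroups and to extensions with compact kernel.

For oligomorphic $H\le G$, let $\widehat{G/H}$ be the closure of the $G$-orbit of the canonical structure of $H$ in the logic action. A point fixed by $H$ in a $G$-flow gives an equivariant continuous map from $\widehat{G/H}$ to that flow.

\begin{fact}[\cite{Zu2}]\label{F:zucker}
If an oligomorphic group $G$ has metrizable universal minimal flow, then this flow is $\widehat{G/H}$ for an oligomorphic extremely amenable $H\le G$, and $G/H$ is its comeager orbit.
\end{fact}

\begin{fact}[{\cite[Theorems 3.4 and 1.2]{JT}}]\label{F:JT}
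Let $G$ be good.
\begin{enumerate}
\item In a probability measure preserving action of $G$, let $\mathcal I_A$ be the $\sigma$-algebra of events that are $G_A$-invariant modulo null sets. Then $\mathcal I_A$ and $\mathcal I_B$ are independent over $\mathcal I_{A\cap B}$.
\item If $G$ is transitive and preserves no linear order, then the uniform measure is the only invariant measure on the space of linear orders of $M$.
\end{enumerate}
\end{fact}

\subsection{Generic expansions}
Let $G$ be good. Let $\eta$ be a linear order on $M$, or a colouring $\eta\in\Sigma^{I_k}$ with $\Sigma$ finite. We write $\eta|F$ for its restriction to $F$, or to the subsets of $F$, and $G_\eta$ for its stabilizer. The uniform product measure is always denoted by $u$.

Call $\eta$ {\bf generic} for $G$ if, whenever $F\subseteq F'$ and $\eta'|F=\eta|F$, some $g\in G_F$ carries $\eta'|F'$ to $\eta|gF'$. A uniformly random $\eta$ is generic, since $F'$ has infinitely many $G_F$-conjugates disjoint outside $F$. For generic $\eta$, back-and-forth gives:
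\begin{equation}\label{E:baf}
\text{if $g\in G$ carries $\eta|F$ to $\eta|gF$, then $gG_F$ meets $G_\eta$.}
\end{equation}

\begin{lemma}\label{L:generic}
Let $\eta$ be generic for a good group $G$.
\begin{enumerate}
\item $G_\eta$ is good.
\item Suppose that $\eta$ is an order or that $G$ preserves an order $<$. If $G$ is amenable, or extremely amenable, then so is $G_\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By genericity and \eqref{E:baf}, $G_\eta$ is oligomorphic without algebraicity. Given $\bar a,\bar b$ and $\bar a'\in(G_\eta)_C\bar a$, take a long disjoint $G$-path from $\bar a$ to $\bar a'$. There is an $\eta'$ which agrees with $\eta$ on $\bar a\bar a'$ and is a copy of $\eta|\bar a\bar b$ on each consecutive pair of terms. For colourings, these prescriptions are compatible by disjointness. For orders, copy $\eta'$ from a disjoint path of the same length for the good group $\Aut(M,\eta)\cong\Aut(\Q,<)$. Genericity now moves our path, over $\bar a\bar a'$, to a $G_\eta$-path.

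(2) Let $J$ be $\Aut(M,\eta)$ if $\eta$ is an order, and $\Aut(M,<,\eta)$ otherwise. It is extremely amenable by the theorems of Ramsey and of Ne\v set\v ril and R\"odl \cite{NR,KPT}.

By cloning and K\"onig's lemma, there is a structure on $M\times M$ which embeds in the canonical structure of $G$, and for which the first projection is an embedding on every set where it is injective. Expand it by pulling back $\eta$ along the second projection, resolving ties arbitrarily. By genericity the result embeds, by a map $e$, in the canonical structure expanded by $\eta$.

For $(g,j)\in G\times J$, the map $a\mapsto e(ga,ja)$ is a pointwise limit of elements of $G_\eta$, so any $f\in\BB(G_\eta)$ can be evaluated at it. This gives a unital algebra homomorphism $\BB(G_\eta)\to\BB(G\times J)$ which is equivariant for the diagonal copy of $G_\eta$. Pull back an invariant mean, or a multiplicative one.
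\end{proof}

\section{Amenable structures have Ramsey expansions}\label{S:ramsey}

An {\bf array flow} is a nonempty closed invariant set $X\subseteq[0,1]^{M^k}$. For $D\subseteq M$, let $x|D$ be the restriction of $x$ to $D^k$, and let $\F_D$ be the $\sigma$-algebra it generates. A probability measure is {\bf $d$-independent} if $\bigvee_{A\in\mathcal A}\F_A$ and $\bigvee_{B\in\mathcal B}\F_B$ are independent whenever $|A\cap B|<d$ for all $A\in\mathcal A$ and $B\in\mathcal B$. This is a weakly closed condition. A $(k+1)$-independent measure is a point mass.

A map from colourings $\eta$ to points of $X$, or to measures on $X$, is {\bf local} if for every $F$ the restriction of its value to $F$ depends only on $\eta|F$. The main goal of this section is the following.

\begin{proposition}\label{P:step}
Let $G$ be admissible and let $\mu$ be a $d$-independent invariant measure on an array flow $X\subseteq[0,1]^{M^k}$, where $1\le d\le k$. There is an admissible $G'\le G$ such that $\mu$ is a weak limit of measures $\int\mu_\eta\,du(\eta)$, where $\eta\mapsto\mu_\eta$ is a local $G'$-equivariant map from some $[n]^{I_k}$ to the $(d+1)$-independent measures on $X$. If $G$ is extremely amenable, we may take $G'=G$.
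\end{proposition}

\begin{corollary}\label{C:fixed}
Every array flow of an admissible group contains a point fixed by an admissible subgroup.
\end{corollary}

\begin{proof}
An ergodic invariant measure exists, and it is $1$-independent by Fact \ref{F:JT}(1). Apply Proposition \ref{P:step} for $d=1,\dots,k$, each time passing to $G'$ and to $\mu_\eta$ for a constant $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main} from Proposition \ref{P:step}]
After naming $\acl(\emptyset)$ and adding a generic order, we may assume that $G=\Aut(\M)$ is admissible. Let $Z$ be its universal minimal flow.

Suppose that the algebra $C(Z)^{G_F}$ of $G_F$-invariant continuous functions is infinite-dimensional. Then it contains some $f\colon Z\to[0,1]$ with infinite range. Let $\bar a$ enumerate $F$. Send $z\in Z$ to the array with $x(g\bar a)=f(g^{-1}z)$ for $g\in G$ and all other entries $0$. The image is a minimal array flow. By Corollary \ref{C:fixed}, one of its points has all entries in a finite set. By minimality all its points have entries in that set, contrary to the choice of $f$.

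So each $C(Z)^{G_F}$ is finite-dimensional. The union of these algebras is dense in $C(Z)$, because $Z$ embeds in the space of multiplicative means on $\BB(G)$. Thus $Z$ is metrizable, and Fact \ref{F:zucker} applies.
\end{proof}

The proof of Proposition \ref{P:step} needs one result from Section \ref{S:covers}. A {\bf gauge group} for $G$ is a product $\OO=\prod_{S\in[M]^d}O_S$ of compact metrizable groups, where $O_S$ depends only on the orbit of $S$. The group $G$ acts on $\OO$ by permuting coordinates.

\begin{proposition}\label{P:gauge}
Let $G$ be admissible and let $\OO$ be a gauge group. Suppose that $\OO\rtimes G$ acts continuously on a compact space on which $\OO$ is transitive. Then some admissible $G'\le G$ has a fixed point.
\end{proposition}

\subsection{Proof of Proposition \ref{P:step}}
Each class of a generic $2$-colouring of points is a copy of the canonical structure. We may therefore regard $M$ as one class of such a colouring of a larger copy $M^+=M\sqcup N$. Let $G^+$ be the automorphism group of the coloured structure. It has no algebraicity, and by \eqref{E:baf} it has the same orbits as $G$ on tuples from $M$. Transport $\mu$ to $M^+$. By invariance, $x|M$ still has law $\mu$.

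For $A\subseteq M$ put $\G_A=\F_{N\cup A}$, and put $\G^j=\bigvee_{|T|\le j}\G_T$.

\begin{claim}\label{Cl:hoover}
For a nonempty family $\mathcal B$ of finite subsets of $M$, the algebras $\G_A$ and $\bigvee_{\mathcal B}\G_B$ are independent over $\bigvee_{\mathcal B}\G_{A\cap B}$. Consequently, $\bigvee_{\mathcal A}\G_A$ and $\bigvee_{\mathcal B}\G_B$ are independent over $\G^j$ whenever all $|A\cap B|\le j$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $f\in L^2(\F_{N_0\cup A})$ with $N_0\subseteq N$ finite. Take a finite $N_1$ with $N_0\subseteq N_1\subseteq N$, and a finite $\mathcal B_1\subseteq\mathcal B$. By genericity, some automorphism of the uncoloured $M^+$ fixes $N_1\cup A$ and moves $(\bigcup\mathcal B_1)\setminus A$ into $N$. It fixes $f$ and carries $\bigvee_{\mathcal B_1}\F_{N_1\cup B}$ into $\bigvee_{\mathcal B}\G_{A\cap B}$. Letting $N_1$ and $\mathcal B_1$ grow, we get
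\[\textstyle\|E(f\mid\bigvee_{\mathcal B}\G_B)\|_2\le\|E(f\mid\bigvee_{\mathcal B}\G_{A\cap B})\|_2.\]
The second algebra is contained in the first, so the two expectations are equal.

For the second statement we may take $\mathcal A$ finite. List as $A_1,A_2,\dots$, in order of size, all sets of size greater than $j$ that lie in a member of $\mathcal A$. By the first statement, $\G_{A_i}$ is independent of $\bigvee_{\mathcal B}\G_B$ over $\G^j\vee\bigvee_{l<i}\G_{A_l}$. Apply the chain rule.
\end{proof}

Let $z=(x|(N\cup T))_{|T|<d}$, which generates $\G^{d-1}$. For $S\in[M]^d$ let $\omega_S=x|(N\cup S)$, and let $\nu^z_S$ be its law given $z$. Claim \ref{Cl:hoover} gives three facts:
\begin{itemize}
\item the $\omega_S$ are independent given $z$;
\item the law of $x|M$ given $(z,\omega)$ is $(d+1)$-independent;
\item if $f$ is a monomial in the entries of $x|F$, where $F\subseteq M$, then $W^f_z(\omega)=E(f\mid z,\omega)$ depends only on $z$ and the $\omega_S$ with $S\subseteq F$.
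\end{itemize}

For fixed $z$, take independent samples $\omega_S^i\sim\nu_S^z$ for $i\in\mathbb N$. For $\phi\colon[M]^d\to\mathbb N$ put $\omega^\phi=(\omega_S^{\phi(S)})_S$. We call $(W^f_z(\omega^\phi))_{f,\phi}$ the {\bf sample array}. It has countably many distinct entries.

\begin{claim}\label{Cl:const}
The law of the sample array is the same for almost all $z$, and it is $G$-invariant.
\end{claim}

\begin{proof}[Proof of Claim]
A mixed moment $t(z)$ of the array is a bounded $\G^{d-1}$-measurable function. It is almost surely $G^+_F$-invariant for some $F\subseteq M$. Approximate it in $L^2$ by a function $t'$ measurable for the join of finitely many $\F_{N_0\cup T}$, with $N_0\subseteq N$ finite and $|T|<d$. Let $D$ be the union of these sets $N_0\cup T$, and choose $h\in G_F^+$ with $hD\cap D\subseteq F$. Then $(N_0\cup T)\cap h(N_0\cup T')\subseteq T$, so $t'$ and $ht'$ are independent by $d$-independence. Both are close to $t$. Hence $t$ has variance zero.

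The construction is $G^+$-equivariant, and $G^+$ has the same orbits as $G$ on tuples from $M$. This gives invariance.
\end{proof}

For $S\in[M]^d$ and a monomial $f$, define a positive Hilbert--Schmidt operator on $L^2(\nu^z_S)$ by the kernel
\[\Theta_{S,f}(\omega_S,\omega_S')=\int W_z^f(\omega_S,\cdot)\,W_z^f(\omega_S',\cdot)\;d\prod_{S'\ne S}\nu^z_{S'}.\]
Squared Hilbert--Schmidt distances between these operators are linear combinations of moments of the sample array, as are the traces of their powers. So the distances, and the nonzero eigenvalues with their multiplicities, are almost surely constant and $G$-invariant.

\begin{claim}\label{Cl:kernel}
Almost surely, $\Theta_{S,gf}=\Theta_{S,f}$ for all $g\in G_S$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $f$ depend on $x|F$, where $F\supseteq S$. The $g\in G_S$ satisfying the claim form a subgroup $V\supseteq G_F$. Since $G$ is oligomorphic, only finitely many distances occur between the operators $\Theta_{S,gf}$. Let $\varepsilon>0$ be smaller than all the nonzero ones.

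As a function of $(z,\omega_S,\omega_S')$, the kernel $\Theta_{S,f}$ is an $L^2$-limit of functions $\sum_{j\le m}1_{E_j}(z)q_j(\omega_S,\omega'_S)$. Here the $E_j$ form a partition, and the $q_j$ depend only on the restrictions to $N_0\cup S$ for a finite $N_0\subseteq N$. We can thus choose $q_1,\dots,q_m$ so that, with probability greater than $1/2$, the kernel is within $\varepsilon/2$ of some $q_j$ in $L^2(\nu^z_S\otimes\nu_S^z)$. The same holds for $\Theta_{S,hf}$, with the same $q_j$, for every $h\in G^+_{N_0\cup S}$.

Take $2m$ such elements $h_i$ with the sets $h_iF$ pairwise disjoint outside $S$. With positive probability two of the kernels $\Theta_{S,h_if}$ are close to the same $q_j$, so their distance is zero. Thus $V$ contains some $g$ with $gF\cap F=S$. By (W), $V\supseteq\langle G_F,G_{gF}\rangle=G_S$.
\end{proof}

Fix a $z$ satisfying all the almost sure statements above. For each $S$, each $G_S$-orbit of monomials $f$, and each nonzero eigenvalue of $\Theta_{S,f}$, choose a real orthonormal basis of the eigenspace. Evaluating all these functions at $\omega_S$ gives a random point $v_S$ in a countable product $V_S$ of Euclidean spaces. We index the factors, called {\bf blocks}, by the eigenvalue and the $G$-orbit of $(S,f)$. Then $V_S$ depends only on the orbit of $S$. Let $O_S$ be the product of the orthogonal groups of the blocks, and let $\OO=\prod_SO_S$.

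Let $\kappa$ be the joint law of $v=(v_S)_S$ and $x|M$, given $z$. As a function of $\omega_S$, $W^f_z$ lies in the closure of the range of $\Theta_{S,f}$. Hence $W^f_z$ is a function of $v$, which we write $W^f(v)$, and it equals $E_\kappa(f\mid v)$. In particular, the sample array and the kernels can be computed from $\kappa$. The group $\OO\rtimes G$ acts continuously on the probability measures on $\prod_SV_S\times X$.

\begin{claim}\label{Cl:gauge}
$g\kappa\in\OO\kappa$ for all $g\in G$.
\end{claim}

\begin{proof}[Proof of Claim]
For both $\kappa$ and $\kappa'=g\kappa$, the coordinates of each block form an orthonormal basis of the corresponding eigenspace. By Claim \ref{Cl:const}, we can couple samples $(v^i_S)$ for $\kappa$ and $(v'^i_S)$ for $\kappa'$ so that the two sample arrays are equal.

For $i\ne j$, the law of large numbers recovers from the array the value at $(v_S^i,v_S^j)$ of the kernel of $\Theta_{S,f}$, and then that of each of its powers. The projection onto a nonzero eigenspace is a Hilbert--Schmidt limit of polynomials in $\Theta_{S,f}$ without constant term, and the polynomials depend only on the spectrum. Therefore, almost surely, in each block
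\[\langle v^i_S,v^j_S\rangle=\langle v'^i_S,v'^j_S\rangle\qquad(i\neq j).\]

Work in one block. Both $\frac1m\sum_{j\le m}v_S^j(v_S^j)^\top$ and $\frac1m\sum_{j\le m}v_S'^j(v_S'^j)^\top$ tend to the identity matrix. Let $o$ be a limit point of the bounded sequence $\frac1m\sum_{j\le m}v_S'^j(v_S^j)^\top$. The displayed equality gives $ov_S^i=v_S'^i$ for all $i$, and then $oo^\top=1$. Collecting the blocks, we get $o\in\OO$ with $ov^i=v'^i$ for all $i$.

Almost surely, for all bounded continuous $q$ and all monomials $f$,
\[\int q(v)f(x)\,d\kappa=\lim_m\frac1m\sum_{i\le m}q(v^i)W^f(v^i),\]
and likewise for $\kappa'$. Since the arrays are equal, $\kappa'=o\kappa$.
\end{proof}

So $\OO\rtimes G$ acts on the compact space $\OO\kappa$. By Proposition \ref{P:gauge} we may choose the bases so that $\kappa$ is invariant under an admissible $G'\le G$. If $G$ is extremely amenable, then $G$ itself has a fixed point in $\OO\kappa$.

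Write $v_S$ as a Borel function of a uniform variable $w_S\in\R/\Z$, with the function depending only on the $G'$-orbit of $S$. Let $W_F(w)$ be the law of $x|F$ given $v$. It depends only on $(w_S)_{S\in[F]^d}$. Since $G'$ preserves an order, we can make these kernels exactly equivariant by choosing versions on orbit representatives. For almost every $w$, they are the marginals of a $(d+1)$-independent measure on $X$. By Claim \ref{Cl:const}, $\int W_F(w)\,dw$ is the marginal of $\mu$ on $F$.

It remains to replace $w$ by finitely many colours. Fix a typical sequence $r_1,r_2,\dots$ of independent uniform points of $\R/\Z$, and fix $n$. Consider families $(\lambda_{F,\iota})$, indexed by the injections $\iota=(\iota_1,\iota_2)\colon[F]^d\to[n]\times\Q$, such that:
\begin{enumerate}
\item[(i)] $\lambda_{F,\iota}$ is a $(d+1)$-independent measure on $X|F$, and the family is compatible with restrictions;
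\item[(ii)] $\lambda_{gF,\iota g^{-1}}=g\lambda_{F,\iota}$ for $g\in G'$;
\item[(iii)] $\lambda_{F,\iota}=W_F((r_{\iota_1(S)})_S)$ whenever $\iota_1$ is injective.
\end{enumerate}
Such families exist. Indeed, choose $r_{j,q}$ independently and uniformly within distance $\delta$ of $r_j$. The measures $W_F((r_{\iota(S)})_S)$ almost surely satisfy (i) and (ii). By the Lebesgue differentiation theorem, they satisfy (iii) in the limit in probability as $\delta\to0$. Pass to a limit point.

These families form a compact flow of the extremely amenable group $\Aut(\Q,<)$, so we may take an invariant one. Order $[M]^d$ lexicographically and fix an increasing map $\ell\colon[M]^d\to\Q$. Let $\mu_\eta$ be the measure with marginals $\lambda_{F,(\eta,\ell)}$. The map $\eta\mapsto\mu_\eta$ is local and $G'$-equivariant. By (iii) and the law of large numbers for $U$-statistics, $\int\mu_\eta\,du\to\mu$ as $n\to\infty$. \qed

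\section{Compact covers split}\label{S:covers}

Throughout this section $G$ is admissible. A {\bf cover} of $G$ is a Polish group $\Gamma$ with a continuous homomorphism onto $G$ whose kernel $K$ is compact. This homomorphism is open and proper. The cover {\bf splits} if some closed subgroup of $\Gamma$ maps bijectively onto \emph{some admissible subgroup} of $G$.

Let $\Gamma_F$ be the preimage of $G_F$. Let $\Gamma^\circ_F$ be the intersection of the kernels of all continuous homomorphisms from $\Gamma_F$ to compact groups, and put $K^F=K\cap\Gamma_F^\circ$. These groups decrease as $F$ grows. Since $G_F$ has no nontrivial homomorphism to a compact group, $K$ maps onto the Bohr compactification of $\Gamma_F$. Hence
\[\Gamma_F=K\Gamma_F^\circ .\]
The cover has {\bf arity} at most $r$ if $\bigcap_{|A|\le r}K^A=1$.

\begin{theorem}\label{T:split}
Every cover of finite arity of an admissible group splits.
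\end{theorem}

\begin{proof}[Proof of Proposition \ref{P:gauge} from Theorem \ref{T:split}]
The stabilizer $\Gamma\le\OO\rtimes G$ of a point is a cover of $G$. Taking the $S$-coordinate is a homomorphism $\Gamma_S\to O_S$, so the arity is at most $d$. Let $\Delta\le\Gamma$ map bijectively onto an admissible $G'$. Then $\Delta_S\cong G'_S$ maps trivially to $O_S$. Hence $\Delta$ fixes a point $o$ of $\OO=(\OO\rtimes G)/G$: choose $o_S$ for one $S$ in each $G'$-orbit and transport it by $\Delta$. Thus $o^{-1}\Delta o=G'$, and $G'$ fixes the $o^{-1}$-translate of our point.
\end{proof}

We prove Theorem \ref{T:split} first when all $K/K^F$ are finite, then when $K$ is abelian, and then in general. For one $F_0$ in each orbit, consider the map $\Gamma/\Gamma_{F_0}^\circ\to G/G_{F_0}$, and let $\Phi_F$ be its fibre over $F\in GF_0$. The group $\Gamma$ permutes these fibres. Every point of $\Phi_F$ has stabilizer $\Gamma_F^\circ$, and $K/K^F$ acts simply transitively on $\Phi_F$.

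\subsection{Finite fibres}

\begin{lemma}\label{L:finite}
A cover of finite arity with all $K/K^F$ finite splits.
\end{lemma}

\begin{proof}
The groups $\Gamma_F^\circ$ are open. Choose $s\in\Phi=\prod_F\Phi_F$ uniformly at random, and write $s|F=(s_A)_{A\subseteq F}$. Almost surely $s$ is generic: if $F\subseteq F'$ and $t|F=s|F$, then some element of $\Gamma^\circ_F$ carries $t|F'$ to a restriction of $s$. Let $\Delta$ be the stabilizer of $s$. By back-and-forth and properness, if $\gamma$ carries $s|F$ to $s|\gamma F$, then $\gamma\Gamma_F^\circ$ meets $\Delta$. Also $\Delta\cap K=1$. So $\Delta$ maps isomorphically onto a closed oligomorphic $G'\le G$ without algebraicity.

For (W), let $C=A\cap B$. The open subgroup $\langle\Gamma_A^\circ,\Gamma_B^\circ\rangle$ of $\Gamma_C^\circ$ maps onto $G_C$. It therefore has finite index in $\Gamma_C$, so it equals $\Gamma^\circ_C$. Now repeat the proof of Lemma \ref{L:generic}(1) for colourings, with $s_A,s_B$ in place of $\bar a,\bar b$. For each consecutive pair $\gamma(s_A,s_B)$ of a disjoint path, where $\gamma\in\Gamma_C^\circ$, prescribe $\gamma s$ on the subsets of $\gamma(A\cup B)$. The prescriptions are compatible because the stabilizer of $s_A$ fixes $s|A$, and similarly for $B$.

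For amenability, let $\BB(\Gamma)=\bigcup_F\ell^\infty(\Gamma/\Gamma^\circ_F)$. For locally constant $q$ on $\Phi$ put $\hat q(\gamma)=q(\gamma^{-1}s)$. Since $s$ has dense orbit, the means $m$ on $\BB(\Gamma)$ with $m(\hat q)=\int q\,du$ for all $q$ form a nonempty compact convex invariant set. As $\Gamma$ is amenable, we may take $m$ invariant.

For $f\in\ell^\infty(\Gamma/\Gamma_F^\circ)$, the functional $q\mapsto m(f\hat q)$ is integration against a bounded $\Gamma_F^\circ$-invariant density on $(\Phi,u)$. This density depends only on the coordinates $A\subseteq F$, because $\Gamma_F^\circ$ moves any finite set of other coordinates off itself. Let $q_{F'}$ be the indicator of $\{t:t|F'=s|F'\}$. It follows that
\[m(f\hat q_{F'})\Big/\int q_{F'}\,du\]
is the same for all $F'\supseteq F$. This number depends only on $f|\Delta$, since $\hat q_{F}$ is the indicator of $\Delta\Gamma_F^\circ$. It therefore defines a mean on $\BB(G')$. The mean is invariant because $\delta q_{F'}=q_{\delta F'}$ for $\delta\in\Delta$.
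\end{proof}

\subsection{Modules}\label{SS:modules}
A {\bf module} is an abelian group with an action of $G$ whose stabilizers are open. We compute $\Ext_G$ in this Grothendieck category, and we regard $\R$ and $\T=\R/\Z$ as trivial modules. Put $P_A=\Z[G/G_A]$. A finitely generated module remains finitely generated over every oligomorphic subgroup.

For a module $N$, let $N^a$ consist of the elements fixed by $G_F$ for some $F\not\ni a$. Put
\[E_S(N)=N\Big/\sum_{a\in S}N^a .\]
We say that $N$ has {\bf degree} at most $d$ if $E_S(N)=0$ whenever $|S|>d$. Degree $-1$ means $N=0$. Finitely generated modules have finite degree.

\begin{lemma}\label{L:symbol}
The functors $E_S$ are exact. If $N$ has degree at most $d$, then $G_S$ acts trivially on $E_S(N)$ for $|S|=d$, and the natural map
$\sigma\colon N\to\bigoplus_{|S|=d}E_S(N)$
has kernel and cokernel of degree less than $d$.
\end{lemma}

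The target of $\sigma$ is thus a finite direct sum of modules $E\otimes P_S$, with $E$ an abelian group.

\begin{proof}
Given $F\supseteq S$, choose clones $a'\notin F$ of the points $a\in S$. For $T\subseteq S$, let $g_T\in G$ fix $F\setminus T$ and send each $a\in T$ to $a'$. For $x$ fixed by $G_F$ put
\begin{equation}\label{E:cog}
Dx=\sum_{T\subseteq S}(-1)^{|T|}g_Tx .
\end{equation}
Then $Dx$ and $x$ have the same image in $E_S(N')$ for every submodule $N'$ containing $x$. Also $Dx=0$ if $x$ is fixed by $G_{F\setminus\{a\}}$ for some $a\in S$. So, for all large $F$, an element $x$ vanishes in $E_S$ if and only if $Dx=0$. Exactness follows from these statements.

Let $|S|=d$ and $b\notin S$. Since $E_{S\cup\{b\}}(N)=0$, every element of $E_S(N)$ is fixed by $G_F$ for some $F\supseteq S$ omitting $b$. By (W) it is fixed by $G_S$. Finally, $E_S(\sigma)$ is an isomorphism for $|S|\ge d$, so exactness gives the last assertion.
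\end{proof}

\begin{lemma}\label{L:noeth}
If $N$ is finitely generated, then so are its submodules, and $\Ext^1_G(N,\T)$ is finite.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the class of modules $N$ such that every $\Ext^n_G(N,-)$ commutes with filtered colimits, and $\Ext_G^n(N,\R)=0$ for $n\ge1$. By the long exact sequence, $\mathcal C$ is closed under extensions and kernels of surjections. The case $n=0$ shows that each $N\in\mathcal C$ is finitely presented. That is, $N$ is finitely generated, and so is the kernel of any surjection onto $N$ from a finitely generated module.

We first show that $P_A\in\mathcal C$, by Cartan's argument from sheaf theory. Let $U,V$ range over $G$-sets with open stabilizers and finitely many orbits. This class is closed under fibre products, as $G$ is oligomorphic. Write $Q(U)=\Hom_G(\Z[U],Q)$. Call a module $Q$ {\bf flabby} if
\[0\to Q(V)\to Q(U)\to Q(U\times_VU)\to\cdots\]
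is exact for every surjection $U\to V$. Injective modules are flabby.

Suppose that $0\to Q\to J\to Q'\to0$ is exact, with $Q$ flabby and $J$ injective. An element of $Q'(V)$ lifts to $J(U)$ for some surjection $U\to V$. Flabbiness of $Q$ corrects the lift to an element of $J(V)$. So $J(V)\to Q'(V)$ is always onto, and therefore $Q'$ is flabby. By dimension shifting, $\Ext_G^n(P_A,Q)=0$ for all flabby $Q$ and $n\ge1$.

The functors $Q\mapsto Q(U)$ commute with filtered colimits, so filtered colimits of flabby modules are flabby. Using functorial injective resolutions, we see that $\Ext_G^n(P_A,-)$ commutes with filtered colimits. The module $Q=\BB(G)$ has $Q(U)=\ell^\infty(U)$. It is flabby, since a set-theoretic section of $U\to V$ contracts the complex. An invariant mean makes $\R$ a direct summand of $\BB(G)$. Hence $P_A\in\mathcal C$. The sequence $0\to P_A\xrightarrow{m}P_A\to P_A/mP_A\to0$ then gives $E\otimes P_A\in\mathcal C$ for all finitely generated $E$.

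Next, every finitely generated $N$ lies in $\mathcal C$, by induction on its degree. The groups $E_S(N)$ in Lemma \ref{L:symbol} are finitely generated, because $N$ is finitely generated over $G_S$. So the target and the cokernel of $\sigma$ lie in $\mathcal C$, and hence so does the image. The kernel is then finitely generated and of lower degree. Thus $N\in\mathcal C$. Applying this to the quotients of $N$ shows that its submodules are finitely generated.

Finally, write $N=P/R$ with $P$ a finite sum of modules $P_A$. We have $\Ext^1_G(P,\T)=0$, since $G_A$ has no nontrivial character. So $\Ext_G^1(N,\T)$ is the cokernel of $\Hom_G(P,\T)\to\Hom_G(R,\T)$. The last group is dual to the finitely generated group of coinvariants of $R$, so the image of $\Hom_G(R,\R)$ has finite index in it. Every element of $\Hom_G(R,\R)$ extends to $P$, because $\Ext_G^1(N,\R)=0$.
\end{proof}

Call a module $N$ {\bf effaceable} if every admissible $G_1\le G$ has an admissible subgroup $G_2$ such that the restriction $\Ext^1_{G_1}(N,\T)\to\Ext^1_{G_2}(N,\T)$ is zero. By the long exact sequence, this property is closed under extensions.

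\begin{lemma}\label{L:efface}
Every module of finite degree is effaceable.
\end{lemma}

\begin{proof}
Fix an admissible $G_1\le G$. We treat four cases in turn.

\smallskip\noindent{\bf Case 1: $N$ is finitely generated of finite exponent.}
By Lemmas \ref{L:symbol} and \ref{L:noeth}, we may assume that $N\subseteq\bigoplus_{|S|=d}E_S$ with all $E_S$ finite. As $\Ext^1_{G_1}(N,\T)$ is finite, it suffices to split one extension $0\to\T\to\tilde N\to N\to0$ over an admissible subgroup.

The group retractions $\tilde N\to\T$ form a compact $G_1$-flow. The gauge group $\OO=\prod_S\hat E_S$ acts transitively on it by translation. Let $\Gamma\le\OO\rtimes G_1$ be the stabilizer of a point, with kernel $K$. The dual $\hat K$ is a finitely generated module of finite exponent. Since $\Gamma_F/\Gamma_F^\circ\cong K/K^F$ is abelian, the dual of $K/K^F$ is a subgroup of $\hat K$ fixed pointwise by $(G_1)_F$. It is finite by Lemma \ref{L:noeth}, applied to the admissible group $(G_1)_F$ on $M\setminus F$. So $\Gamma$ splits by Lemma \ref{L:finite}. As in the deduction of Proposition \ref{P:gauge}, an admissible subgroup fixes a retraction.

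\smallskip\noindent{\bf Case 2: $N$ is finitely generated.}
The torsion submodule falls under Case 1, so assume that $N$ is torsion-free. Let $m$ be the order of $\Ext^1_{G_1}(N,\T)$. The sequence $0\to N\xrightarrow{m}N\to N/mN\to0$ shows that $\Ext_{G_1}^1(N/mN,\T)\to\Ext_{G_1}^1(N,\T)$ is onto. Apply Case 1.

\smallskip\noindent{\bf Case 3: $N=E\cdot U$.}
Here $U$ is a submodule of $P=P_S$, $E$ is any abelian group, and $E\cdot U$ is the image of $E\otimes U$ in $E\otimes P$. We find one subgroup that works for all $E$.

Put $U_m=\{x\in P:mx\in U\}$ for $m\geq1$. Only finitely many of these modules are distinct, since the torsion of $P/U$ has finite exponent. By Case 2, choose $G_2\le G_1$ witnessing effaceability of $U$, and then $G_3\le G_2$ witnessing it for all $P/U_m$. This handles $E=\Z$. For $E=\Z/m$, use the exact sequence
\[0\to U_m\xrightarrow{m}U\to E\cdot U\to0 .\]
Over $G_2$, a class in $\Ext^1_{G_1}(E\cdot U,\T)$ dies on $U$, so it is the boundary of some $\chi\in\Hom_{G_2}(U_m,\T)$. This $\chi$ extends to an element of $\Hom_{G_3}(P,\T)$. That group is a torus, so the extension has the form $m\chi'$. Then $\chi$ is the pullback of $\chi'|U$ along $m\colon U_m\to U$, and its boundary vanishes over $G_3$.

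Direct sums give all finitely generated $E$. For general $E$, an extension of $E\cdot U$ has a nonempty compact set of $G_3$-invariant retractions over $E'\cdot U$, for each finitely generated $E'\le E$. The inverse limit of these sets is nonempty.

\smallskip\noindent{\bf Case 4: $N$ has degree at most $d$.}
By induction on $d$ and Lemma \ref{L:symbol}, we may assume that $N\subseteq\bigoplus_{|S|=d}E_S$ with $E_S=E_S(N)$. Fix an orbit representative $S$, and let $c\in P_S$ be the result of applying \eqref{E:cog} to the generator. Only finitely many orbits of elements $c$ arise in this way, so one of them arises for arbitrarily large $F$. Let $U_S\subseteq P_S$ be the submodule it generates.

Given $e\in E_S$, choose $x\in N$ with $S$-component $e$. For large $F$, the operator $D$ kills the other components, so $Dx=e\otimes c$. Hence $N$ contains the finite direct sum $N_0=\bigoplus E_S\cdot U_S$, taken over orbit representatives. This module is effaceable by Case 3. Since $E_S(N_0)=E_S$, the quotient $N/N_0$ has degree less than $d$.
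\end{proof}

\begin{lemma}\label{L:abelian}
A cover of finite arity with abelian kernel splits.
\end{lemma}

\begin{proof}
Let the arity be at most $r$. The space $\Phi=\prod_{|A|\le r}\Phi_A$ is a torsor under the compact abelian group $\prod_{|A|\le r}K/K^A$, and $K$ acts freely on it. The group $G$ acts affinely on $\Phi/K$.

The continuous affine maps $\Phi/K\to\T$ form a module, since each depends on finitely many coordinates. This module is an extension of a module $N$ by the constants $\T$. Here $N$ is a submodule of $\bigoplus_{|A|\le r}\widehat{K/K^A}$, so it has degree at most $r$. By Lemma \ref{L:efface}, some admissible $G'$ fixes a retraction onto $\T$. By Pontryagin duality, this retraction is evaluation at a point $Ks$, which $G'$ then fixes. The stabilizer of $s$ in the preimage of $G'$ maps bijectively onto $G'$.
\end{proof}

\subsection{Proof of Theorem \ref{T:split}}
Put $L_a=\bigcap_{F\not\ni a}K^F$ and $L_S=\bigcap_{a\in S}L_a$, with $L_\emptyset=K$. These are closed normal subgroups of $K$. The cover has {\bf degree} at most $d$ if $L_S=1$ whenever $|S|>d$. The degree is at most the arity.

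Passing to a closed subgroup of $\Gamma$ that covers an admissible subgroup of $G$ can only shrink the groups $K^F$ and $L_S$. If $R\le K$ is closed and normal in $\Gamma$, then $\Gamma/R$ is a cover with $(K/R)^F=K^FR/R$.

We use the following observation twice. Let $F_n$ increase to $M\setminus\{a\}$, let $\gamma_n\in\Gamma^\circ_{F_n}$, and let $k\in K$. Since $K$ normalizes each $\Gamma_F^\circ$,
\begin{equation}\label{E:limit}
\text{every limit point $k'$ of $\gamma_nk\gamma_n^{-1}$ satisfies $kk'^{-1}\in L_a$.}
\end{equation}

\begin{claim}\label{Cl:onto}
If $\Gamma/R$ has finite arity, then $L_S(\Gamma)$ maps onto $L_S(\Gamma/R)$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $kR\in L_S(\Gamma/R)$ and $a\in S$. Apply \eqref{E:limit} with each $\gamma_n$ moving $a$. For any $F$ and large $n$ we have $a\notin\gamma_n^{-1}F$, so $\gamma_nk\gamma_n^{-1}\in K^FR$. Thus $k'\in\bigcap_FK^FR=R$. Moreover, if $k\in L_b$ for some $b\ne a$, then $k'\in L_b$. Replace $k$ by $kk'^{-1}$, and do this for each $a\in S$ in turn.
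\end{proof}

We argue by induction on the degree $d$, simultaneously for all admissible groups and all finite arities. Degree $-1$ means $K=1$. Let $d\ge0$, and let $S$ range over $[M]^d$. For $S\ne S'$ the groups $L_S$ and $L_{S'}$ commute, since they are normal in $K$ and $L_S\cap L_{S'}=L_{S\cup S'}=1$.

\begin{claim}\label{Cl:central}
$\Gamma_S^\circ$ centralizes $L_S$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $a\notin S$. Since $L_S\cap L_a=1$, \eqref{E:limit} gives $\gamma_nl\gamma_n^{-1}\to l$ for all $l\in L_S$ and all choices of $\gamma_n$. Let $\chi$ be an irreducible character of $L_S$. By orthogonality of characters and dominated convergence, $\Gamma^\circ_{F_n}$ fixes $\chi$ for large $n$. So the $K$-orbit of $\chi$, which is finite, is preserved by $G_F$ for some $F\supseteq S$ omitting $a$. By (W) it is preserved by $G_S$.

The conjugation representation of $\Gamma_S$ on $L^2(L_S)$ is therefore a sum of finite-dimensional representations. Hence it is trivial on $\Gamma_S^\circ$.
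\end{proof}

Let $C_S$ be the centralizer of $L_S$ in $K$, and put
\[R_1=\bigcap_SL_SC_S,\qquad R_2=\bigcap_SC_S.\]
The cover $\Gamma/R_1$ has arity at most $d$, because $K^S\le C_S$. It has degree less than $d$ by Claim \ref{Cl:onto}, because $R_1$ contains every $L_S$. By induction it splits. Taking a preimage, we get a cover $\Gamma_1\le\Gamma$ of an admissible group $G_1$, with kernel $R_1$. By Claim \ref{Cl:central}, $(\Gamma_1)_S=R_1(\Gamma_1)_S^\circ$ acts on $L_S$ by inner automorphisms.

For each $S$, choose an isomorphism $j_S\colon L_{S_0}\to L_S$ given by conjugation in $\Gamma_1$, where $S_0$ represents the $G_1$-orbit of $S$. Let $\Gamma_2$ be the closed subgroup of those $\gamma\in\Gamma_1$ with $\gamma j_S(\cdot)\gamma^{-1}=j_{\gamma S}$ for all $S$. For an arbitrary $\gamma\in\Gamma_1$, the two sides differ by an inner automorphism of $L_{\gamma S}$. Since the $L_S$ commute and $R_1$ is compact, one element of $R_1$ corrects all these differences. So $\Gamma_2$ covers $G_1$, and its kernel is $R_2$.

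Now $L_S(\Gamma_2)\le L_S\cap R_2$ lies in the centre $Z(R_2)$. The cover $\Gamma_2/Z(R_2)$ has finite arity. Indeed, if $k\in R_2^AZ(R_2)$ for all $|A|\le r$, then $[k,R_2]\subseteq\bigcap_{|A|\le r}R_2^A$, which is trivial for large $r$. By Claim \ref{Cl:onto} this cover has degree less than $d$, so it splits. Taking a preimage leaves a cover of finite arity with the abelian kernel $Z(R_2)$, and Lemma \ref{L:abelian} applies. \qed

\medskip
This completes the proof of Theorem \ref{T:main}.

\section{Amenable structures have random Ramsey expansions}\label{S:random}

It suffices to prove Theorem \ref{T:UE} for the universal minimal flow of a good amenable group $G$. Indeed, the universal minimal flow of $\Aut(\M)$ is induced from that of its good finite index subgroup, and by amenability invariant measures lift along factor maps.

Fix a generic order $<$. By Section \ref{S:ramsey}, the universal minimal flow of $G_<$ is $Z=\widehat{G_</H}$, with $H$ oligomorphic and extremely amenable. Let $Y=\widehat{G/H}$, with base point $y^*$. Each $y\in Y$ includes a linear order, and $Z$ consists of the $y$ whose order is $<$.

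Write $Y_F$ and $Z_F$ for the finite sets of restrictions to $F$, and $Y_{F,\prec}$ for the part of $Y_F$ with order $\prec$. Recording only the $H$-types assigned to $k$-tuples maps $Z$ onto a minimal array flow $Z^{(k)}$ of $G_<$.

\subsection{The ordered case}

\begin{lemma}\label{L:Hgood}
$H$ is good.
\end{lemma}

\begin{proof}
Fix $k$. By Corollary \ref{C:fixed}, some $x\in Z^{(k)}$ is fixed by an admissible $G'\le G_<$. By minimality, $x$ and the image of $y^*$ have the same finite patterns. Since $G'$ has no algebraicity and $k$ is arbitrary, $H$ has none.

The point $x$ gives a map $\alpha$ from $G'$-types of length at most $k$ to $H$-types. A point of $\widehat{G_</G'}$ fixed by $H$ gives a map $\beta$ in the other direction. Both commute with passing to subtuples. The composite $\alpha\beta$ induces an endomorphism of the minimal flow $Z^{(k)}$, so it permutes the $H$-types of each length at most $k$.

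Given $\bar a,\bar b$ and $\bar a'\in H_C\bar a$, take $k$ large and write the $H$-type of $\bar a\bar b\bar a'$ as $\alpha\beta(t)$. Let $\bar c\bar d\bar c'$ realize $\beta(t)$. Since $\alpha\beta$ is injective, $\bar c$ and $\bar c'$ have the same $G'$-type, so a $G'$-path joins them. The pattern of $x$ on this path and $\bar d$ occurs in $y^*$. Up to an element of $H$, this gives an $H$-path from $\bar a$ to $\bar a'$.
\end{proof}

Let $\zeta$ be generic for $H$. Then a local $H_\zeta$-equivariant map $\psi$ extends to a local $H$-equivariant map with $\zeta$ as an extra variable. Indeed, put $\psi(h\zeta,\eta)=h\psi(h^{-1}\eta)$, which is local by \eqref{E:baf}, and extend by continuity.

\begin{lemma}\label{L:approx}
Let $H'$ be admissible and extremely amenable. Every $1$-independent invariant measure on an array flow $X\subseteq[0,1]^{M^k}$ of $H'$ is a weak limit of measures $\psi_*u$, with $\psi\colon\Sigma^{I_k}\to X$ local and equivariant.
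\end{lemma}

\begin{proof}
We prove this for $d$-independent measures and all such $H'$, by downward induction on $d$. The case $d=k+1$ is trivial. By Proposition \ref{P:step}, it suffices to approximate $\int\mu_\eta\,du$.

Let $\zeta$ be a generic value of $\eta$. By Lemma \ref{L:generic} and induction, $\mu_\zeta$ is approximated by $\psi_*u$ with $\psi$ local and $H'_\zeta$-equivariant. Extend $\psi$ as above. For any $F$, finitely many translates $h\zeta$ represent all colourings of the subsets of $F$, and $\psi(h\zeta,\cdot)_*u$ approximates $\mu_{h\zeta}$. Average over these translates.
\end{proof}

Let $\psi\colon\Sigma^{I_k}\to Z^{(k)}$ be local and $H$-equivariant. For $|F|\le k$, define $\phi_\eta^F\colon Z_F\to Z_F$ by
\[\phi^F_\eta\big((gy^*)|F\big)=\big(g\psi(g^{-1}\eta)\big)|F\qquad(g\in G_<).\]
These maps are well defined, depend only on $\eta|F$, commute with restrictions, and form a $G_<$-equivariant family. For each $\eta$ they combine to a continuous map $\phi_\eta\colon Z^{(k)}\to Z^{(k)}$.

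\begin{lemma}\label{L:rigid}
Every $\phi_\eta^F$ is a bijection.
\end{lemma}

\begin{proof}
Choose $m\geq1$ so that all the maps $\epsilon_\eta=(\phi_\eta)^m$ are idempotent, and suppose that some $\epsilon_\eta$ is not the identity. Fix a default colour. By locality, we may assume that $\eta$ has the default colour on all sets not contained in some finite $A$. Choose such an $\eta$ with $|A|$ minimal. Then $\epsilon_\eta^F$ is the identity unless $A\subseteq F$.

The colouring $g\eta$ depends only on $gA$. Compose the maps $\epsilon_{g\eta}$ over all $G_<$-translates $gA$, in lexicographic order. On each $Z_F$ only finitely many factors act, so this defines a continuous map $Z^{(k)}\to Z^{(k)}$. It is equivariant, hence onto by minimality. So every factor is bijective on every $Z_F$. A bijective idempotent is the identity, a contradiction.
\end{proof}

\begin{lemma}\label{L:uniform}
Let $\zeta$ be a colouring of points which is generic for $H$. Every $1$-independent $(G_<)_\zeta$-invariant measure $\mu$ on $Z$ has uniform marginals on all $Z_F$.
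\end{lemma}

\begin{proof}
Take $k\ge|F|$. By Lemma \ref{L:approx} for $H_\zeta$, we can approximate the image of $\mu$ in $Z^{(k)}$ by $\psi(\zeta,\cdot)_*u$, with $\psi$ local and $H$-equivariant. By genericity, each $q\in Z_F$ equals $(gy^*)|F$ for some $g\in(G_<)_\zeta$. Since $g\mu=\mu$, the law of $\phi^F_{(\zeta,\eta)}(q)$ for random $\eta$ approximates the marginal of $\mu$. Now let $q$ be uniform. By Lemma \ref{L:rigid}, that law is then exactly uniform.
\end{proof}

Apply this with one colour to an ergodic measure. We find that the uniform measures on the sets $Z_F$ are the marginals of a $G_<$-invariant measure $m_Z$ on $Z$.

\begin{lemma}\label{L:realize}
Let $b\notin F$, and let $r\in Z_{F\cup\{b\}}$ restrict to $q\in Z_F$. Let $b_1,b_2,\dots$ be distinct $(G_<)_F$-conjugates of $b$. For $m_Z$-almost every $y$ with $y|F=q$, some $y|(F\cup\{b_i\})$ is the corresponding copy of $r$.
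\end{lemma}

\begin{proof}
Let $p_n$ be the probability that $y|F=q$ and no $i\le n$ works. By Fact \ref{F:JT}(1), the restrictions $y|(F\cup\{b_i\})$ are independent and identically distributed over $\mathcal I_F$. So $p_n$ does not depend on the choice of the $b_i$.

By uniformity, every element of $Z_F$ has the same number $l$ of extensions to $F\cup\{b\}$. Take $n=lj$, and choose the $b_i$ so that $y^*|(F\cup\{b_i\})$ runs $j$ times through the extensions of $y^*|F$. Approximate $m_Z$ by $\psi_*u$, with $k>|F|$. Condition on a value of $\eta|F$ for which $\psi(\eta)|F=q$. The events that $\psi(\eta)|(F\cup\{b_i\})$ is the copy of $r$ are then independent. By Lemma \ref{L:rigid}, their probabilities sum to $j$. Hence $p_n\le e^{-j}$.
\end{proof}

\subsection{Proof of Theorem \ref{T:UE}}
We first compare different orders. Let $<'$ be an order generic for $H$. By Lemma \ref{L:generic}, $H_{<'}$ fixes some $y'\in Y$ whose order is $<'$. By \eqref{E:baf}, the rule $\tau_{g<'}(gy^*)=gy'$ extends to a continuous $G$-equivariant map $(\prec,y)\mapsto\tau_\prec(y)\in Y$. The point $\tau_\prec(y)$ has order $\prec$, and its restriction to $F$ depends only on the restrictions of $\prec$ and $y$.

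For $\eta\in[n]^M$, let $<^\eta$ sort the points first by colour and then by $<$. Apply Lemma \ref{L:rigid} to $\psi(\eta)=\tau_<\tau_{<^\eta}(y^*)$. It shows that $\tau_\prec\colon Y_{F,<}\to Y_{F,\prec}$ is injective for every order $\prec$ on $F$. By equivariance, the same holds with any order in place of $<$. So all the sets $Y_{F,\prec}$ have the same size, and $\tau$ gives bijections between them.

List the orbits of $G$ on $M$. Fix an invariant order on each orbit that has one, and call the other orbits {\bf free}. Let $L$ be the flow of linear orders which place the orbits consecutively in the listed sequence and extend the fixed orders. Let $Y^L\subseteq Y$ be its preimage, and let $\mu$ be an ergodic invariant measure on $Y^L$.

The closure of the action of $G$ on an orbit is good, by the path criterion. By Fact \ref{F:JT}(2), the order on each free orbit is uniformly random. It is therefore induced by uniform marks $\xi_a\in[0,1]$, the limiting ranks, which are almost surely equivariant functions of $y$. By Fact \ref{F:JT}(1), the variables $(y|F,\xi|F)$ for disjoint sets $F$ are independent. In particular, the order on $F$ is uniform among those allowed by $L$.

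Let $\zeta\in[n]^M$ be generic for $H$. Condition $y|F$ on the event that $\lceil n\xi_a\rceil=\zeta(a)$ for all $a\in F$ in free orbits. By the independence just noted, these laws are the marginals of a $1$-independent $G_\zeta$-invariant measure $\mu_\zeta$. By Lemma \ref{L:uniform}, $(\tau_<)_*\mu_\zeta=m_Z$.

If $\zeta$ is injective on $F$, then the marginal of $\mu_\zeta$ on $F$ lives on a single $Y_{F,\prec}$, so it is uniform there. By genericity of $\zeta$ and invariance of $\mu$, the same holds for every injective colouring of $F$. Letting $n\to\infty$, we conclude that $\mu$ has uniform marginal on $Y^L_F=\bigcup_{\prec\in L}Y_{F,\prec}$.

Thus $Y^L$ has exactly one invariant measure, and it has full support. Every subflow carries an invariant measure, so $Y^L$ is minimal. It is the universal minimal flow, because $Y$ maps to every $G$-flow.

Finally, call $y\in Y^L$ generic if, for all $F$, $b$ and $r\in Y^L_{F\cup\{b\}}$ extending $y|F$, some $g\in G_F$ carries $r$ to a restriction of $y$. Almost surely, infinitely many conjugates $gb$ realize the order prescribed by $r$. Given the whole order $\prec$, the marginals of $y$ are uniform on the sets $Y_{F',\prec}$, each of which is a translate of some $Z_{F''}$. The bound on $p_n$ in Lemma \ref{L:realize} therefore shows that almost every $y$ is generic. The generic points form a $G_\delta$ set, and by back-and-forth they form one orbit. This orbit is conull and comeager. \qed

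\subsection{Proof of Corollary \ref{C:main}}
Let $G=\Aut(\M)$. If $G$ is amenable, then Theorems \ref{T:main} and \ref{T:UE} and Fact \ref{F:zucker} give a random $\omega$-categorical Ramsey expansion.

Suppose that $G$ has an amenable open subgroup. Then some $G_A$ is amenable, and naming $A$ preserves the hypotheses on $\M$. So there is a $G_A$-invariant probability measure $m$ on $G_A/H$, with $H$ oligomorphic and extremely amenable. A convex combination of the translates of $m$, with a positive weight for each coset of $G_A$, is quasi-invariant on $G/H$.

Conversely, let $H$ be extremely amenable and let $G/H$ carry a quasi-invariant measure. By \cite[Theorem 1.1]{Tsa}, every non-singular action of an oligomorphic group is a countable union of actions induced from probability measure preserving actions of open subgroups. So some open $V\le G$ preserves a probability measure on $G/H$. In the invariant case, take $V=G$. One of the countably many $V$-orbits, say $V/V_0$, has positive measure. The group $V_0$ is open in a conjugate of $H$, hence amenable. In any $V$-flow, integrating the translates of a $V_0$-invariant measure over $V/V_0$ gives a $V$-invariant measure. \qed

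\section{Examples}\label{S:ex}

\begin{example}[Extending partial automorphisms]
Let $\mathcal K$ be a strong amalgamation class in a finite relational language whose limit weakly eliminates imaginaries. If $\mathcal K$ has the extension property for partial automorphisms, then the automorphism group of the limit is amenable \cite{KR}. By Theorems \ref{T:main} and \ref{T:UE}, $\mathcal K$ has finite Ramsey degrees and the group is uniquely ergodic.
\end{example}

\begin{example}[Two-graphs]
The generic two-graph is the reduct of the random graph which records the parity of the number of edges in each triple. Its age has the extension property for partial automorphisms, but adding a linear order does not make it Ramsey: one must also name a graph in the switching class \cite{EHKN}. The gauge group $(\Z/2)^M$ acts transitively on that class by switching. This is the simplest case in which Proposition \ref{P:gauge} must pass to a proper subgroup.
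\end{example}

\begin{example}[The circular order]
The dense circular order has no algebraicity and weakly eliminates imaginaries \cite{JJ}. Its automorphism group is not amenable, while the stabilizer of a point is $\Aut(\Q,<)$. It has a quasi-random Ramsey expansion but no random one.
\end{example}

\begin{example}[The hypotheses]
Take the amenable structure of \cite{BHJN}, with automorphism group $G$, and replace each point by an infinite equivalence class. The new structure is $\omega$-categorical without algebraicity, and its group $\Sym(\mathbb N)\wr G$ is amenable. This group maps onto $G$, so its universal minimal flow is not metrizable. Thus weak elimination of imaginaries cannot be dropped from Theorem \ref{T:main}.

An infinite-dimensional vector space over a finite field weakly eliminates imaginaries and has amenable automorphism group. It is highly algebraic, and the invariant measure does not concentrate on the comeager orbit \cite{Zu1}. Thus the hypothesis on algebraicity cannot be dropped from Theorem \ref{T:UE}.
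\end{example}

\end{document}
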